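\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,booktabs}

\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\D{\mathsf D}
\def\sN{\mathsf N}
\def\sP{\mathsf P}
\def\Db{\mathsf{D^b}}
\def\Dsg{\mathsf D_{\rm Sg}^{\Z}}
\def\La{\Lambda}
\def\Lotimes{\otimes^{\operatorname L}}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\at}{at}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
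\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Diagonal dimension of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal dimension of a smooth projective variety of dimension $d$ lies between $d$ and $2d$, and for curves it equals $d$ exactly in the Fano case.
We bound it for arithmetically Gorenstein Fano varieties by a computation in the stable category of maximal Cohen-Macaulay modules.
It follows that it equals $d$ for every smooth cubic hypersurface with $d\geq 2$ and every smooth Gushel-Mukai variety with $d\geq 4$.
For a very general Fano complete intersection of index $\ell$ and largest degree $p$, we show that it equals $\max\{d,\,2d-2\lceil 2\ell/p\rceil\}$, with a possible error of one when $p$ divides $2\ell-1$.
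In particular, a very general Fano hypersurface has diagonal dimension $d$ if and only if its degree is at most $3$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
We work over an algebraically closed field $k$. In statements about very general varieties, $k=\C$.

A resolution of the diagonal by external products builds every object of a derived category from a fixed one, in a functorial way.
The model is Beilinson's resolution for $\P^d$, which has length $d$.
Ballard and Favero \cite{BF} defined the \emph{diagonal dimension} $\Ddim X$ of a variety $X$ as the least length of such a resolution, where direct summands are allowed (Definition \ref{dfn.dd}).
If $X$ is smooth and projective, then
\begin{equation}\label{eq.basic}
\dim X\leq \Rdim X\leq \Ddim X\leq 2\dim X,
\end{equation}
where $\Rdim X$ is the Rouquier dimension of the derived category (\cite{Ro}, \cite[Lemma 2.16]{BF}).
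Elagin and Lunts \cite{EL} developed the general theory of this invariant; see \cite{LP} for recent work.
Its value is completely known in dimension one.

\begin{thm}[{Olander \cite{Ol}; Bhaduri, Goldberg and Robotis \cite[Theorem B]{BGR}}]\label{thm.curve}
Let $X$ be a smooth projective curve, or more generally a tame smooth projective orbifold curve.
Then $\Ddim X=1$ if $X$ is Fano, and $\Ddim X=2$ otherwise.
\end{thm}

In higher dimension, the equality $\Ddim X=\dim X$ is known for varieties with a suitable tilting object \cite[Theorem 1]{BF} and for smooth toric varieties \cite{FH}, \cite{HHL}.
The Hodge numbers of all these varieties satisfy $h^{i,j}=0$ for $i\neq j$.
We are not aware of a computation of $\Ddim X$ for any Fano variety without this property.
Two questions thus remain: whether every Fano variety satisfies $\Ddim X=\dim X$, and whether this equality can hold when the Hodge numbers rule out a tilting object.
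In this paper, we answer the first question negatively and the second affirmatively, by computing the diagonal dimension of Fano complete intersections.

Our starting point is Ueyama's skew generalization \cite[Theorem 1.5]{U} of Kapranov's theorem on quadrics \cite{K}.
There, Orlov's theorem \cite{O1} is used to divide the derived category into line bundles and the stable category of maximal Cohen-Macaulay modules.
The extension groups that control the length of resolutions are then computed in the stable category.
The outcome is a tilting object whose endomorphism algebra has global dimension exactly the dimension of the quadric.
We carry out the same division on $X\times X$.
The stable category is no longer semisimple and in general has no tilting object, so we replace the spinor modules by syzygies of truncations of the coordinate ring.

\begin{ntn}\label{nota}
We fix the following data.
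\begin{enumerate}
\item $R$ is a commutative graded Gorenstein domain, generated by $R_1$ over $R_0=k$, such that $X=\Proj R$ is smooth of dimension $d\geq 1$.
\item $\ell$ is the Gorenstein parameter, that is, $\omega_R\cong R(-\ell)$. We assume $\ell>0$, so $X$ is Fano.
\item $M_a:=R_{\geq a}(a)$ for $a\geq 0$.
\item For $s\geq 0$, we say that $R$ \emph{satisfies $(\mathrm T_s)$} if, for all $a\gg0$,
\[\Tor_i^R(M_a,k)_j=0\quad\text{whenever $i<s$ and $j\geq 2\ell$.}\]
\end{enumerate}
\end{ntn}

Our main theorem is the following.

\begin{thm}[Theorem \ref{thm.main}]\label{thm.main.i}
In the setting of Notation \ref{nota}, suppose that $R$ satisfies $(\mathrm T_s)$ for some $0\leq s\leq d$. Then $\Ddim X\leq 2d-s$.
\end{thm}

For complete intersections, this bound is sharp or off by one.
We call a complete intersection \emph{very general} if the coefficients of its equations are algebraically independent over $\Q$.

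\begin{ntn}\label{nota.ci}
Let $X\subset\P^{n-1}$ be a smooth complete intersection of dimension $d\geq1$, given by forms $f_1,\dots,f_c$ of degrees $2\leq p_1\leq\dots\leq p_c=p$, where $c\geq1$. Assume that $\ell=n-\sum_j p_j$ is positive. Put
\[
q:=\Big\lceil \frac{2\ell}{p}\Big\rceil,\qquad
e:=\begin{cases}1&\text{if $p$ divides $2\ell-1$,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{ntn}

\begin{thm}[Propositions \ref{prop.up} and \ref{prop.low}]\label{thm.ci}
Let $X$ be as in Notation \ref{nota.ci}.
\begin{enumerate}
\item $\Ddim X\leq\max\{d,\,2d-2q+e\}$.
\item If $X$ is very general, then $\Ddim X\geq\max\{d,\,2d-2q\}$.
\end{enumerate}
\end{thm}

The two bounds agree unless $e=1$ and $2q\leq d$. In particular, they agree whenever $p$ is even.
In the remaining case they differ by one, and we do not decide between the two values.

\begin{cor}[Corollaries \ref{cor.kos} and \ref{cor.ci}]\label{cor.i}
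\leavevmode
\begin{enumerate}
\item The equality $\Ddim X=d$ holds for every smooth $d$-dimensional variety of the following kinds:
cubic hypersurfaces with $d\geq2$;
complete intersections of $c$ quadrics with $d\geq 2c-2$;
Gushel-Mukai varieties with $d\geq4$.
\item A very general Fano hypersurface of dimension $d$ satisfies $\Ddim X=d$ if and only if its degree is at most $3$.
\end{enumerate}
\end{cor}

For a quadric we have $q=d$, and we recover the value given by Kapranov's tilting bundle.
A complex cubic of dimension at least $3$ has nonzero Hodge numbers off the diagonal, so it has no tilting object.
A very general quartic threefold is Fano and has diagonal dimension $4$, so Theorem \ref{thm.curve} does not extend to higher dimension.
By \eqref{eq.basic}, the varieties in Corollary \ref{cor.i} (1) also satisfy Orlov's conjecture $\Rdim X=\dim X$ \cite{O2}.
The equality $\Ddim X=\dim X$ is a stronger property, since curves of positive genus have Rouquier dimension $1$ \cite{O2}.

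We prove Theorem \ref{thm.main.i} in Section 3. Complete intersections are treated in Section 4.

\section{Preliminaries}

\subsection{Basic Notation}
For a graded module $M$, we write $M(s)$ for the shift with $M(s)_i=M_{s+i}$, and $M_{\geq s}$ for the truncation. An unadorned tensor product of modules is taken over $k$.
For a variety $Y$, we write $\Db(Y)$ for the bounded derived category of coherent sheaves.
We denote by $\cO_\Delta$ the structure sheaf of the diagonal of $X\times X$, and by $\Delta_*$ the direct image under the diagonal embedding.

In the setting of Notation \ref{nota}, we have $\omega_X\cong\cO_X(-\ell)$ and $H^0(\cO_X(i))=R_i$ for all $i$.
Moreover, $H^j(\cO_X(i))=0$ if $0<j<d$, or if $j=d$ and $i>-\ell$.

Let $S$ be the symmetric algebra of $R_1$.
For $a\gg0$, the module $M_a$ has a linear free resolution over $S$ \cite{EG}. This is the only property of $M_a$ that we need in order to verify $(\mathrm T_s)$.

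\subsection{Diagonal Dimension}
Let $B$ be an object of a triangulated category.
Let $[B]_0$ be the class of finite direct sums of shifts of $B$.
Let $[B]_m$ be the class of objects $F$ that fit into a triangle $F'\to F\to F''\to F'[1]$ with $F'\in[B]_0$ and $F''\in[B]_{m-1}$.
Let $\langle B\rangle_m$ be the class of direct summands of objects of $[B]_m$.
By the octahedral axiom, $[B]_{i+j+1}$ consists of the extensions of objects of $[B]_j$ by objects of $[B]_i$.

\begin{dfn}[{\cite[Definition 2.15]{BF}}]\label{dfn.dd}
The \emph{diagonal dimension} $\Ddim X$ is the least $m$ such that $\cO_\Delta\in\langle G\boxtimes H\rangle_m$ for some $G,H\in\Db(X)$.
\end{dfn}

Lower bounds will come from the following form of the ghost lemma (cf.\ \cite[Lemma 4.11]{Ro}, \cite{BIKO}).

\begin{lem}\label{lem.ghost}
Let $\theta_1,\dots,\theta_r:\id\to[2]$ be natural transformations that vanish on $[B]_1$. Then their composite $\id\to[2r]$ vanishes on $\langle B\rangle_{2r-1}$.
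\end{lem}

\begin{proof}
By naturality, it suffices to treat $F\in[B]_{2r-1}$, and we may assume $r\geq2$.
Take a triangle $F'\to F\to F''\to F'[1]$ with $F'\in[B]_1$ and $F''\in[B]_{2r-3}$.
The morphism $\theta_{1,F}$ vanishes on $F'$, so it factors through some $w:F''\to F[2]$.
Let $\psi$ be the composite of $\theta_2,\dots,\theta_r$. Then $\psi_{F[2]}\circ w=w[2r-2]\circ\psi_{F''}$, which is zero by induction.
\end{proof}

\subsection{Stable Cohomology}
Let $A$ be a finitely generated commutative graded Gorenstein algebra with $A_0=k$.
The \emph{graded singularity category} $\Dsg(A)$ is the quotient of the bounded derived category of finitely generated graded modules by the perfect complexes.
We use two facts due to Buchweitz \cite[Chapters 4--6]{Bu}.
First, $\Dsg(A)$ is equivalent to the stable category of graded maximal Cohen-Macaulay modules. In particular, every object is isomorphic to a module.
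Second, let $L$ and $K$ be finitely generated graded modules, and put $L^\vee=\RHom_A(L,A)$. Then there is a long exact sequence
\begin{equation}\label{eq.buch}
\cdots\to H^i(L^\vee\Lotimes_AK)_0\to\Ext^i_A(L,K)_0\to\Hom_{\Dsg(A)}(L,K[i])\to H^{i+1}(L^\vee\Lotimes_AK)_0\to\cdots,
\end{equation}
in which the middle map is induced by the quotient functor.

\section{Short Resolutions of the Diagonal}

Notation \ref{nota} is in force in this section.

\subsection{Stable Hochschild Cohomology}
We begin by introducing a cohomological functor on bimodules, and we prove the vanishing that will bound the length of our resolution.

The algebra $A:=R\otimes R$ is Gorenstein and $\Z^2$-graded.
Let $\D$ be the bounded derived category of finitely generated $\Z^2$-graded $A$-modules, and let $\pi:\D\to\Db(X\times X)$ be sheafification.
A \emph{product module} is a finite direct sum of modules $M\otimes N$, where $M$ and $N$ are finitely generated graded $R$-modules.
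Note that $\pi(M\otimes N)=\widetilde M\boxtimes\widetilde N$.
Let $\sN\subset\D$ be the thick subcategory generated by all the modules $M\otimes R(j)$ and $R(j)\otimes M$.

We also regard $A$ as $\Z$-graded by total degree. Then $R$ is a graded $A$-module via multiplication.
For $K\in\D$, we pass to the total grading and define
\[h^i(K):=\Hom_{\Dsg(A)}(R,K[i]).\]
Since $\omega_A\cong A(-2\ell)$ and $R$ is Cohen-Macaulay of codimension $d+1$ over $A$, we have $\RHom_A(R,A)\cong R(\ell)[-d-1]$.
Thus, for a module $K$, \eqref{eq.buch} becomes
\begin{equation}\label{eq.les}
\Tor^A_{d+1-i}(R,K)_\ell\to\Ext^i_A(R,K)_0\to h^i(K)\to\Tor^A_{d-i}(R,K)_\ell .
\end{equation}
We will also use the standard isomorphisms of graded vector spaces
\[\Tor^A_i(R,M\otimes N)\cong\Tor_i^R(M,N),\qquad \Ext^i_A(R,M\otimes k)\cong\Ext^i_R(k,M).\]

\begin{lem}\label{lem.h}
\leavevmode
\begin{enumerate}
\item If $K$ is a module and $i\geq d+2$, then $\Ext^i_A(R,K)_0\to h^i(K)$ is bijective.
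\item If $K\in\sN$, then $h^i(K)=0$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Both outer terms of \eqref{eq.les} vanish.

(2) By symmetry, it suffices to treat $K=M\otimes R(j)$.
By \eqref{eq.les}, $h^{-1}(M\otimes R(j))$ embeds in $\Tor^R_{d+1}(M,R(j))=0$ for every module $M$.
The functor $-\otimes R(j)$ preserves perfect complexes, so it descends to the singularity categories.
Given $i$, choose a module $M'$ with $M'\cong M[i+1]$ in $\Dsg(R)$. Then $h^i(M\otimes R(j))\cong h^{-1}(M'\otimes R(j))=0$.
\end{proof}

\begin{lem}\label{lem.van}
Suppose that $R$ satisfies $(\mathrm T_s)$. Then, for $a\gg0$,
\[h^i\big(M_a\otimes R(a+\ell)_{\geq1-\ell}\big)=0\quad\text{for } d-s+2\leq i\leq d+1.\]
\end{lem}

\begin{proof}
Let $Q=R(a+\ell)/R(a+\ell)_{\geq1-\ell}$.
By Lemma \ref{lem.h} (2), the group in question is isomorphic to $h^{i-1}(M_a\otimes Q)$.
The module $Q$ has a finite filtration with factors $k(j)$, where $j\geq\ell$.
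So it is enough to prove that $h^i(M_a\otimes k(j))=0$ for $d-s<i\leq d$ and $j\geq\ell$.
By \eqref{eq.les}, there is an exact sequence
\[\Ext^i_R(k,M_a)_j\to h^i(M_a\otimes k(j))\to\Tor^R_{d-i}(M_a,k)_{j+\ell}.\]
The right term vanishes by $(\mathrm T_s)$, because $d-i<s$ and $j+\ell\geq2\ell$.
Since $\Ext^i_R(k,R)=0$ for $i\leq d$, the left term is a quotient of $\Ext^{i-1}_R(k,R(a)/M_a)_j$.
The module $R(a)/M_a$ lives in negative degrees, and the minimal free resolution of $k$ is generated in nonnegative degrees.
Hence this group vanishes for $j\geq0$.
\end{proof}

\subsection{Reduction to the Stable Category}
We now show that, beyond length $d$, the only obstruction to shortening a resolution of the diagonal is detected by $h^1$.

Consider the $\Z^2$-graded $A$-module $\La$ with $\La_{(i,j)}=R_{i+j}$. For $b,c\geq0$, put
\[\La^{b,c}:=\bigoplus_{i\geq-b,\ j\geq-c}\La_{(i,j)}\subset\La.\]
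This submodule is generated by the copies of $1\in R_0$ in the bidegrees $(i,-i)$ with $-b\leq i\leq c$, and $\pi\La^{b,c}=\cO_\Delta$.
We have $\La^{b+1,c}/\La^{b,c}\cong k(b+1)\otimes R(-b-1)\in\sN$, and similarly in the second index.
By Lemma \ref{lem.h} (2), all inclusions between the modules $\La^{b,c}$ induce isomorphisms on $h^*$.

\begin{lem}\label{lem.key}
Let $K$ be a finitely generated $\Z^2$-graded $A$-module, let $m\geq d$, and let $\xi:\La^{b,c}\to K[m+1]$ be a morphism in $\D$.
If $h^1(\xi)=0$, then $\pi\xi=0$.
\end{lem}

\begin{proof}
Let $\iota:\La^{b,c}\to\La^{b+1,c}$ be the inclusion.
Let $t:\La^{b,c}\to\La^{b+1,c}$ be the $A$-linear map of bidegree $(-1,1)$ that sends $\La_{(i,j)}$ identically to $\La_{(i-1,j+1)}$.
Both maps are bijective in large bidegrees, so $\pi\iota$ and $\pi t$ are isomorphisms.
In total degree $g\geq0$, the source consists of copies of $R_g$ indexed by $-b\leq i\leq g+c$, and the target has one more copy.
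Hence there is an exact sequence of $\Z$-graded modules
\[0\to\La^{b,c}\xrightarrow{\ \iota-t\ }\La^{b+1,c}\to R\to0,\]
in which the last map sums the components. Let $\delta\in\Ext^1_A(R,\La^{b,c})_0$ be its class.

Since $h^1(\xi)=0$, the element $\xi\delta\in\Ext^{m+2}_A(R,K)_0$ maps to zero in $h^{m+2}(K)$.
As $m+2\geq d+2$, Lemma \ref{lem.h} (1) gives $\xi\delta=0$.
Therefore $\xi=\eta\circ(\iota-t)$ for some $\eta\in\Ext_A^{m+1}(\La^{b+1,c},K)$ of total degree $0$.
Write $\eta$ as a finite sum $\sum_r\eta_r$, where $\eta_r$ has bidegree $(r,-r)$. Comparing bidegrees, we get
\[\eta_0\iota-\eta_1t=\xi,\qquad \eta_r\iota=\eta_{r+1}t\quad(r\neq0).\]
Thus, for $r\neq0$, we have $\pi\eta_r=0$ if and only if $\pi\eta_{r+1}=0$.
Since $\eta_r=0$ for $|r|\gg0$, it follows that $\pi\eta_0=0$ and $\pi\eta_1=0$. Hence $\pi\xi=0$.
\end{proof}

\begin{prop}\label{prop.red}
Let $m\geq d$, and let $W=(W^{-m}\to\dots\to W^0)$ be a complex of product modules.
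Suppose that there is a morphism $u:W\to\La^{b,c}$ in $\D$ such that $h^1(u)$ is surjective. Then $\Ddim X\leq m$.
\end{prop}

\begin{proof}
Since $W$ has no terms in positive degrees, $u$ is represented by a chain map.
We add a finitely generated free module to each term, starting in degree $0$, so as to cover the cokernel of $u$ and then the successive kernels.
This gives an exact sequence
\[0\to K\to U^{-m}\to\dots\to U^0\to\La^{b,c}\to0\]
such that each $U^j$ is a product module, $W$ is a subcomplex of $U$, and the augmentation extends $u$.
Consider the resulting triangle $U\to\La^{b,c}\xrightarrow{\xi}K[m+1]\to U[1]$.
We have $\xi u=0$, so $h^1(\xi)=0$. By Lemma \ref{lem.key}, $\pi\xi=0$.
Thus $\cO_\Delta$ is a direct summand of $\pi U$.
If $G$ and $H$ are the direct sums of all the first and second factors that occur in $\pi U$, then $\pi U\in\langle G\boxtimes H\rangle_m$.
\end{proof}

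\subsection{A Family of Maximal Cohen-Macaulay Modules}
The complex $W$ will be obtained from the $d$-th syzygies of the point modules of $R$, taken in a family over $X$.

Let $\cR=\cO_X\otimes R$. Finitely generated graded $\cR$-modules are the same as graded coherent sheaves on the Gorenstein scheme $X\times\Spec R$.
Let $\Db(\cR)$ be their bounded derived category, with its duality $\cG^\vee=\operatorname R\!\mathcal Hom_\cR(\cG,\cR)$.
Let $\sP\subset\Db(\cR)$ be the thick subcategory generated by the modules $V\otimes R(j)$, where $V$ is a vector bundle on $X$. It is stable under the duality.
We define graded $\cR$-modules
\[\cE:=\bigoplus_{j\geq0}\cO_X(j),\qquad \cE':=\bigoplus_{j\geq1-\ell}\cO_X(j+\ell),\]
where the summand indexed by $j$ has degree $j$.

\begin{lem}\label{lem.dual}
There is an isomorphism $\cE^\vee\cong\cE'[-d]$.
\end{lem}

\begin{proof}
The module $\cE$ is the structure sheaf of the total space $Z$ of $\cO_X(-1)$, which is a smooth closed subscheme of codimension $d$ in $X\times\Spec R$.
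The graded canonical sheaves of $Z$ and $X\times\Spec R$ are $\omega_X\otimes\cE_{\geq1}$ and $\omega_X\otimes R(-\ell)$, respectively.
Duality for the closed embedding gives $\cE^\vee\cong(\cE_{\geq1})(\ell)[-d]=\cE'[-d]$.
\end{proof}

Choose an exact sequence
\[0\to\cF\to\cP_{d-1}\to\dots\to\cP_0\to\cE\to0,\]
where each $\cP_i$ is a finite direct sum of modules $V\otimes R(j)$.
By Lemma \ref{lem.dual}, $\mathcal Ext^i_\cR(\cF,\cR)\cong\mathcal Ext^{i+d}_\cR(\cE,\cR)=0$ for $i>0$. So $\cF^\vee$ is again a module.
Put $\cG:=\cF[d]$. The sequence defines a morphism $\phi:\cE\to\cG$, and the cones of $\phi$ and $\phi^\vee:\cG^\vee\to\cE^\vee$ lie in $\sP$.

For $T\in\Db(X\times X)$ and $\cG_1,\cG_2\in\Db(\cR)$, we define
\[B_T(\cG_1,\cG_2):=\operatorname R\!\Gamma\big(X\times X,\ T\Lotimes(\cG_1\boxtimes\cG_2)\big)\in\D.\]
This is exact in each of the three variables. For vector bundles $V_1$ and $V_2$, the K\"unneth formula gives
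\begin{equation}\label{eq.kun}
B_{V_1\boxtimes V_2}(\cG_1,\cG_2)\cong\operatorname R\!\Gamma(X,V_1\otimes\cG_1)\otimes\operatorname R\!\Gamma(X,V_2\otimes\cG_2).
\end{equation}

\begin{lem}\label{lem.zig}
For every $T$, the morphisms
\[B_T(\cG,\cG^\vee)\xleftarrow{\ \alpha\ }B_T(\cE,\cG^\vee)\xrightarrow{\ \beta\ }B_T(\cE,\cE^\vee)\]
induced by $\phi$ and $\phi^\vee$ give isomorphisms on $h^*$.
\end{lem}

\begin{proof}
By Lemma \ref{lem.h} (2), it suffices to show that $B_T(\cG_1,\cG_2)\in\sN$ if $\cG_1$ or $\cG_2$ lies in $\sP$.
For $T=V_1\boxtimes V_2$ this follows from \eqref{eq.kun}, since one of the two factors is a perfect complex over $R$.
Such objects generate $\Db(X\times X)$ as a thick subcategory.
\end{proof}

Put $T_0:=\Delta_*\omega_X[d]$.

\begin{lem}\label{lem.counit}
For $b,c\gg0$, there is a morphism $u_0:B_{T_0}(\cG,\cG^\vee)\to\La^{b,c}$ in $\D$ that induces isomorphisms on $h^*$.
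\end{lem}

\begin{proof}
The functor that forgets the bigrading has an exact right adjoint, which sends $R$ to $\La$.
Hence, for $U\in\D$, morphisms $U\to\La$ in the derived category of all $\Z^2$-graded $A$-modules correspond to morphisms $R\Lotimes_AU\to R$ in the derived category of graded $R$-modules.
By the projection formula,
\[R\Lotimes_AB_{T_0}(\cG_1,\cG_2)\cong\operatorname R\!\Gamma\big(X,\ \omega_X[d]\otimes\cG_1\Lotimes_\cR\cG_2\big).\]
Grothendieck duality for $X\times\Spec R\to\Spec R$ and the tensor-Hom adjunction now give a bijection
\[\Theta:\Hom(\cG_2,\cG_1^\vee)\cong\Hom(\cG_1\Lotimes_\cR\cG_2,\cR)\cong\Hom\big(B_{T_0}(\cG_1,\cG_2),\La\big),\]
natural in $\cG_1$ and $\cG_2$.
Put $u_0=\Theta(\id_{\cG^\vee})$ and $v=\Theta(\id_{\cE^\vee})$. By naturality,
\begin{equation}\label{eq.sq}
u_0\alpha=\Theta(\phi^\vee)=v\beta .
\end{equation}

Since $\cO_X(i)$ has no higher cohomology for $i>-\ell$, Lemma \ref{lem.dual} gives
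\[B_{T_0}(\cE,\cE^\vee)\cong\bigoplus_{i\geq0,\ j\geq1-\ell}\operatorname R\!\Gamma(X,\cO_X(i+j))=\La^{0,\ell-1}.\]
So $v$ is a nonzero homomorphism of $\Z^2$-graded modules $\La^{0,\ell-1}\to\La$.
It multiplies the generator $1_i$ of bidegree $(i,-i)$ by a scalar.
The relations $(x\otimes1)1_i=(1\otimes x)1_{i+1}$ for $x\in R_1$ show that these scalars are all equal.
Thus $v$ is a nonzero multiple of the inclusion.

The module $\La$ is the directed union of the $\La^{b,c}$, and $\Hom(U,-)$ commutes with directed unions of modules for $U\in\D$.
Hence, for $b,c\gg0$, the morphisms $u_0$ and $v$ factor through $\La^{b,c}$ in such a way that \eqref{eq.sq} still holds.
Now $h^*(v)$, $h^*(\alpha)$ and $h^*(\beta)$ are isomorphisms, and therefore so is $h^*(u_0)$.
\end{proof}

\subsection{Main Result}
We can now assemble the resolution.

\begin{thm}\label{thm.main}
If $R$ satisfies $(\mathrm T_s)$ for some $0\leq s\leq d$, then $\Ddim X\leq2d-s$.
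\end{thm}

\begin{proof}
Put $m=2d-s\geq d$.
Choose $a_0\geq0$ such that, for all $a\geq a_0$, the conclusion of Lemma \ref{lem.van} holds and the sheaves $\cO_X(a)\otimes\cF$ and $\cO_X(a)\otimes\cF^\vee$ have no higher cohomology.
The latter is possible by Serre vanishing for $X\times\Spec R\to\Spec R$.

Resolve $\Delta_*\omega_X^{-2}$ by sheaves $P_j$, each a finite direct sum of copies of $\cO(-a_j,-a_j)$ with $a_j\geq a_0$.
Since $\Ext^{2d+1}$ vanishes on coherent sheaves on $X\times X$, the sheaf $\Delta_*\omega_X^{-2}$ is a direct summand of the complex $P=(P_{2d}\to\dots\to P_0)$, as in \cite[Proposition 7.9]{Ro}.
Its derived dual is $\Delta_*\omega_X[-d]$.
Hence $T_0$ is a direct summand of the shifted dual complex
\[C:=P^\vee[2d]=(C^{-2d}\to\dots\to C^0),\]
whose terms are sums of line bundles $\cO(a,a)$ with $a\geq a_0$.
Let $C'\subset C$ be the subcomplex of the terms in degrees $\geq-m$.

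We abbreviate $B_T=B_T(\cG,\cG^\vee)$, which is isomorphic to $B_T(\cF,\cF^\vee)$.
By \eqref{eq.kun} and the choice of $a_0$, the terms of $C'\otimes(\cF\boxtimes\cF^\vee)$ have no higher cohomology, and their global sections are product modules.
Thus $B_{C'}$ is represented by a complex $W$ of product modules in degrees $-m,\dots,0$.

For $m<j\leq2d$ and $a\geq a_0$, Lemmas \ref{lem.zig} and \ref{lem.dual} and \eqref{eq.kun} give
\[h^1\big(B_{\cO(a,a)[j]}\big)\cong h^{1+j}\big(B_{\cO(a,a)}(\cE,\cE^\vee)\big)\cong h^{1+j-d}\big(M_a\otimes R(a+\ell)_{\geq1-\ell}\big).\]
As $d-s+2\leq1+j-d\leq d+1$, this group vanishes by Lemma \ref{lem.van}.
Therefore $h^1(B_{C/C'})=0$, and $h^1(B_{C'})\to h^1(B_C)$ is surjective.
The map $B_C\to B_{T_0}$ is a split epimorphism. By Lemma \ref{lem.counit}, the composite
\[W\cong B_{C'}\to B_C\to B_{T_0}\xrightarrow{\ u_0\ }\La^{b,c}\]
is surjective on $h^1$. Proposition \ref{prop.red} gives $\Ddim X\leq m$.
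\end{proof}

Recall that a \emph{Gushel-Mukai variety} is a dimensionally transverse intersection of the cone over $\operatorname{Gr}(2,5)\subset\P^9$ with a linear subspace and a quadric.

\begin{cor}\label{cor.kos}
If $R$ is Koszul, then $\Ddim X\leq\max\{d,\,2d-2\ell\}$.
In particular, $\Ddim X=d$ for every smooth Gushel-Mukai variety of dimension $d\geq4$.
\end{cor}

\begin{proof}
Over a Koszul algebra $R$, a module with a linear resolution over $S$ has a linear resolution over $R$ \cite{AE}.
So $\Tor^R_i(M_a,k)$ is concentrated in degree $i$ for $a\gg0$, and $(\mathrm T_s)$ holds for $s=\min\{d,2\ell\}$.

The coordinate ring of the cone over $\operatorname{Gr}(2,5)$ is Gorenstein and Koszul.
Both properties pass to quotients by regular sequences of linear and quadratic forms (see \cite{BaFr} for the second).
A Gushel-Mukai variety has $\ell=d-2$, so $2d-2\ell=4\leq d$. The reverse inequality is \eqref{eq.basic}.
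\end{proof}

\section{Complete Intersections}

In this section $X$ is as in Notation \ref{nota.ci}, and $R=S/(f_1,\dots,f_c)$.

\subsection{The Upper Bound}

\begin{prop}\label{prop.up}
We have $\Ddim X\leq\max\{d,\,2d-2q+e\}$.
\end{prop}

\begin{proof}
Let $a\gg0$, and let $F$ be the linear resolution of $M_a$ over $S$.
The Shamash-Eisenbud construction \cite[Section 7]{E} gives a graded free resolution of $M_a$ over $R$ with $i$-th term
\[\bigoplus_{0\leq j\leq i/2}D_j\otimes(F_{i-2j}\otimes_SR),\]
where $D_j$ is the $j$-th divided power of $\bigoplus_t k(-p_t)$.
The $j$-th summand is generated in degrees at most $jp+i-2j$.
Since $p\geq2$, the space $\Tor_i^R(M_a,k)$ lives in degrees at most $jp$ if $i=2j$, and at most $jp+1$ if $i=2j+1$.

By the definition of $q$, we have $(q-1)p<2\ell$. Moreover, $(q-1)p+1<2\ell$ if $e=0$.
Hence $(\mathrm T_{2q-e})$ holds, and we apply Theorem \ref{thm.main} with $s=\min\{d,2q-e\}$.
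\end{proof}

\subsection{The Lower Bound}
From now on $k=\C$. Let $N=\bigoplus_j\cO_X(p_j)$ be the normal bundle, and let $\cT=T_{\P^{n-1}}|_X$.
We write $\partial$ for the connecting maps of the sequence $0\to T_X\to\cT\to N\to0$ and of its twists.
For $\kappa\in H^1(X,T_X)=\Ext^1(\Omega_X,\cO_X)$, we define a natural transformation $\theta^\kappa:\id\to[2]$ on $\Db(X\times X)$ by
\[\theta^\kappa_F:F\xrightarrow{\ \at_F\ }F\otimes\Omega_{X\times X}[1]\to F\otimes\operatorname{pr}_2^*\Omega_X[1]\xrightarrow{\ \id\otimes\operatorname{pr}_2^*\kappa\ }F[2],\]
where $\at_F$ is the Atiyah class.
Let $X_\kappa$ be the first-order deformation of $X$ with class $\kappa$.
By a theorem of Huybrechts and Thomas \cite{HT}, $\theta^\kappa_F$ vanishes if and only if $F$ is the derived restriction of a perfect complex on $X\times X_\kappa$.

\begin{lem}\label{lem.ks}
Suppose that $X$ is very general and $\kappa\in\partial H^0(N)$. Then $\theta^\kappa$ vanishes on $[G\boxtimes H]_1$ for all $G,H\in\Db(X)$.
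\end{lem}

\begin{proof}
Up to sign, $\kappa$ is the class of the deformation with equations $f_j+\epsilon g_j$, for some forms $g_j$ of degree $p_j$.
The coefficients of the $f_j$ are algebraically independent, so there is a derivation $\nabla$ of $\C$ over $\Q$ with $\nabla(f_j)=g_j$ coefficientwise.
Then $X_\kappa$ is the base change of $X$ along the ring homomorphism $\C\to\C[\epsilon]/(\epsilon^2)$, $z\mapsto z+\epsilon\nabla(z)$.
The projection $\rho:X_\kappa\to X$ is a morphism of schemes, in general not over $\C$, that restricts to the identity of $X$.

Hence $G\boxtimes H$ is the restriction of $G\boxtimes\operatorname L\!\rho^*H$.
By the K\"unneth formula, a morphism between two shifts of $G\boxtimes H$ is a finite sum of morphisms $\varphi\boxtimes\psi$. Each of these is the restriction of $\varphi\boxtimes\operatorname L\!\rho^*\psi$.
So every morphism between objects of $[G\boxtimes H]_0$ extends to $X\times X_\kappa$, and therefore so does its cone.
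\end{proof}

\begin{lem}\label{lem.hkr}
Let $\kappa_1,\dots,\kappa_r\in H^1(T_X)$. If $\kappa_1\wedge\dots\wedge\kappa_r\neq0$ in $H^r(\wedge^rT_X)$, then the composite of $\theta^{\kappa_1},\dots,\theta^{\kappa_r}$ is nonzero on $\cO_\Delta$.
\end{lem}

\begin{proof}
The local-to-global spectral sequence $E_2^{i,j}=H^i(\wedge^jT_X)\Rightarrow\Ext^{i+j}(\cO_\Delta,\cO_\Delta)$ is multiplicative, with the wedge product on $E_2$.
It degenerates by the Hochschild-Kostant-Rosenberg theorem \cite{Sw}, \cite{Y}.
A computation with the Koszul complex shows that the $\operatorname{pr}_2^*\Omega_X$-component of $\at_{\cO_\Delta}$ induces $\pm\id$ in
\[H^0\big(\mathcal Ext^1(\cO_\Delta,\cO_\Delta\otimes\operatorname{pr}_2^*\Omega_X)\big)=H^0(T_X\otimes\Omega_X).\]
So $\theta^\kappa_{\cO_\Delta}$ lies in the first step of the filtration, with image $\pm\kappa$ in $E_\infty^{1,1}$.
The composite therefore lies in the $r$-th step, with image $\pm\kappa_1\wedge\dots\wedge\kappa_r\neq0$ in $E_\infty^{r,r}$.
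\end{proof}

The next lemma is a variant of the classical computation of the Yukawa coupling of a hypersurface \cite{CG}.

\begin{lem}\label{lem.yuk}
Put $r=d-q$, and assume $r\geq1$. Then there are $\kappa_1,\dots,\kappa_r\in\partial H^0(N)$ with $\kappa_1\wedge\dots\wedge\kappa_r\neq0$.
\end{lem}

\begin{proof}
Let $U=H^0(N(-p))\neq0$. We first find $y\in U$ such that $\tau:=\partial y\in H^1(T_X(-p))$ satisfies $\tau^d\neq0$ in $H^d(\wedge^dT_X(-dp))$.
The normal sequence gives an exact sequence
\[0\to\wedge^dT_X\to\wedge^d\cT\to\wedge^{d-1}\cT\otimes N\to\dots\to\Sym^dN\to0,\]
and hence an iterated connecting map
\[\gamma:\Sym^dU=H^0(\Sym^dN(-dp))\to H^d(\wedge^dT_X(-dp)).\]
By pulling back the normal sequence along $y:\cO_X(p)\to N$, we see that $\gamma(y^d)$ is a nonzero multiple of $(\partial y)^d$.
The elements $y^d$ span $\Sym^dU$, so it suffices to show that $\gamma\neq0$. We have
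\begin{equation}\label{eq.ker}
\dim\ker\gamma\leq\sum_{j=1}^d\dim H^{j-1}\big(\wedge^j\cT\otimes\Sym^{d-j}N(-dp)\big),
\end{equation}
and $\Sym^{d-j}N(-dp)$ is a sum of line bundles $\cO_X(-a)$ with $a\geq jp$.

Let $V=R_1^*$, which has dimension $n$. The Euler sequence gives a resolution
\[0\to\wedge^j\cT\to\wedge^{j+1}V\otimes\cO_X(j+1)\to\wedge^{j+2}V\otimes\cO_X(j+2)\to\cdots.\]
The sheaves $\cO_X(i)$ have no intermediate cohomology, and $j-1<d$. So $H^{j-1}(\wedge^j\cT(-a))$ is a subquotient of the kernel of
\[\wedge^{2j}V\otimes R_{2j-a}\to\wedge^{2j+1}V\otimes R_{2j+1-a}.\]
For $a>2j$ this kernel is zero. For $a=2j$ it is zero unless $2j=n$, in which case it is one-dimensional.
Thus $\gamma$ is injective if $p\geq3$.
If $p=2$, then $\dim U=c$, and $c\geq2$ because a quadric hypersurface has $r=0$.
In this case at most one $j$ contributes to \eqref{eq.ker}, and its contribution is at most $\dim\Sym^{d-j}U<\dim\Sym^dU$.
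So $\gamma\neq0$ in all cases.

Since $\wedge^dT_X\cong\cO_X(\ell)$, Serre duality identifies $H^d(\wedge^dT_X(-dp))$ with the dual of $R_{dp-2\ell}$.
Hence there is a monomial $g$ of degree $dp-2\ell$ with $g\tau^d\neq0$.
As $qp\geq2\ell$, we have $dp-2\ell\geq rp$, so we can write $g=g_1\cdots g_rg'$ with $\deg g_i=p$.
Put $\kappa_i=g_i\tau=\partial(g_iy)$. Then $\kappa_1\wedge\dots\wedge\kappa_r\wedge g'\tau^{q}=g\tau^d\neq0$.
\end{proof}

\begin{prop}\label{prop.low}
If $X$ is very general, then $\Ddim X\geq\max\{d,\,2d-2q\}$.
\end{prop}

\begin{proof}
By \eqref{eq.basic}, we may assume $r=d-q\geq1$. Take $\kappa_1,\dots,\kappa_r$ as in Lemma \ref{lem.yuk}.
For all $G$ and $H$, the composite of the $\theta^{\kappa_i}$ vanishes on $\langle G\boxtimes H\rangle_{2r-1}$ by Lemmas \ref{lem.ks} and \ref{lem.ghost}.
It does not vanish on $\cO_\Delta$ by Lemma \ref{lem.hkr}. Hence $\Ddim X\geq2r$.
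\end{proof}

\subsection{Consequences}
Propositions \ref{prop.up} and \ref{prop.low} prove Theorem \ref{thm.ci}. We record the most useful special cases. Parts (1) and (2) below hold over any algebraically closed field.

\begin{cor}\label{cor.ci}
\leavevmode
\begin{enumerate}
\item A smooth complete intersection of $c$ quadrics with $d\geq2c-2$ has $\Ddim X=d$.
\item A smooth complete intersection of $c_2\geq0$ quadrics and $c_3\geq1$ cubics with $d\geq4c_2+8c_3-6$ has $\Ddim X=d$. This includes every smooth cubic hypersurface with $d\geq2$.
\item A very general Fano complete intersection of $c$ quadrics has $\Ddim X=\max\{d,2c-2\}$.
\item A very general Fano hypersurface has $\Ddim X=d$ if and only if its degree is at most $3$.
\end{enumerate}
\end{cor}

\begin{proof}
(1), (3) Here $e=0$ and $q=\ell=d+1-c$, so $2d-2q=2c-2$.

(2) Here $\ell=d+1-c_2-2c_3$, and the hypothesis says that $4\ell\geq3d-2$.
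Checking the three residues of $2\ell$ modulo $3$, we find $2q-e=\lceil4\ell/3\rceil\geq d$.

(4) Degrees at most $3$ are covered by (1), (2) and Beilinson's resolution.
If $p\geq4$, then $\ell=d+2-p\leq d-2$, so $q\leq\lceil(d-2)/2\rceil\leq(d-1)/2$. Hence $2d-2q\geq d+1$.
\end{proof}

Table \ref{tab} lists the values for hypersurfaces of small dimension.

\begin{table}[h]
\centering
\begin{tabular}{lccccccc}
\toprule
&$p=2$&$p=3$&$p=4$&$p=5$&$p=6$&$p=7$&$p=8$\\
\midrule
$d=3$&3&3&4&&&&\\
$d=4$&4&4&6&6&&&\\
$d=5$&5&5&6&8&8&&\\
$d=6$&6&6&8&8 or 9&10&10&\\
$d=7$&7&7&8&10&12&12&12\\
\bottomrule
\end{tabular}
\medskip
\caption{Diagonal dimension of a very general Fano hypersurface of dimension $d$ and degree $p$}
\label{tab}
\end{table}

\begin{rem}
Kuznetsov and Perry \cite{KP} showed that the orthogonal complement of $\cO_X,\dots,\cO_X(\ell-1)$ in $\Db(X)$ has upper Serre dimension $\sigma=d-2\ell/p$.
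Our number $2d-2q$ equals $2\lfloor\sigma\rfloor$.
So the diagonal dimension of a very general Fano complete intersection is the larger of $d$ and $2\lfloor\sigma\rfloor$, apart from the case left open in Theorem \ref{thm.ci}.
For hypersurfaces, that case occurs exactly when $p\geq5$ and $p$ divides $2d+3$.
\end{rem}

\end{document}
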